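\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Dilated Walls and the Membership Problem]{Dilated Walls and the Membership Problem in Artin Groups and Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The right-angled Artin group on a cycle of length at least five is shown to contain a finitely generated free subgroup with unsolvable membership problem.
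It follows that the membership problem in the four strand braid group is unsolvable, and that an Artin group has solvable membership problem exactly when it is coherent.
We also construct a hyperbolic group containing a free subgroup of rank two with unsolvable membership problem.
Both constructions use the dilated walls of Woodhouse to simulate a register machine.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup $H$ of a finitely generated group $G$ has \emph{solvable membership problem} if an algorithm decides which words in the generators of $G$ represent elements of $H$.
The \emph{uniform} membership problem for $G$ takes a finite generating set of $H$ as part of the input.
Mihailova found a finitely generated subgroup of $F_2\times F_2$ with unsolvable membership problem \cite{Mihailova}.
Makanina used it to show that the problem is unsolvable in the braid group $B_n$ for $n\geq 5$ \cite{Makanina}.
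The group $B_4$ does not contain $F_2\times F_2$ \cite{Akimenkov}, and its membership problem is a question of Makanin \cite[Problem 6.24]{Kourovka}.
Kapovich, Weidmann and Myasnikov solved the uniform problem for right-angled Artin groups whose graph is \emph{chordal}, that is, has no induced cycle of length at least four \cite{KWM}.
The cycle of length four gives $F_2\times F_2$, and the longer cycles were left open.
Membership in sub\emph{monoids} was settled for right-angled Artin groups by Lohrey and Steinberg \cite{LS}, and for all Artin groups by Gray and Nyberg-Brodda \cite{GNB}.
This paper settles the corresponding questions for subgroups.

\begin{defn}
Let $\Gamma$ be a finite simplicial graph with each edge $uv$ labelled by an integer $m_{uv}\geq 2$.
The \emph{Artin group} $A(\Gamma)$ is generated by the vertices, with one relation $uvu\cdots=vuv\cdots$ for each edge, both sides having length $m_{uv}$.
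An edge is \emph{heavy} if its label exceeds $2$, and $A(\Gamma)$ is \emph{right-angled} if no edge is heavy.
We write $C_n$ for the cycle of length $n$ with all labels $2$.
\end{defn}

\noindent Our first result is proven in Section \ref{sec:cycles}.

\begin{thm}\label{mainA}
For every $n\geq 5$ the group $A(C_n)$ has a finitely generated free subgroup with unsolvable membership problem.
\end{thm}

\begin{cor}\label{cor:braids}
Each of the following groups has a finitely generated free subgroup with unsolvable membership problem:
\begin{enumerate}
\item the braid group $B_n$ for $n\geq 4$;
\item $\Aut(F_n)$ for $n\geq 2$;
\item the mapping class group of an orientable surface of genus $g$ with $p$ punctures, for $3g-3+p\geq 2$.
\end{enumerate}
\end{cor}

\noindent Theorem \ref{mainA} is false for $n=4$, because finitely presented subgroups of $F_2\times F_2$ have solvable membership problem \cite{BM}.
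Bridson had found finitely presented subgroups with unsolvable membership problem in certain right-angled Artin groups, and in mapping class groups of large genus \cite{Bridson}.
The mapping class groups not listed in Corollary \ref{cor:braids} are virtually free.

Theorem \ref{mainA} leads to a complete classification.

\begin{thm}\label{mainB}
For an Artin group $A(\Gamma)$ the conditions below are equivalent.
\begin{enumerate}
\item\label{B1} The uniform membership problem for $A(\Gamma)$ is solvable.
\item\label{B2} Every finitely generated subgroup of $A(\Gamma)$ has solvable membership problem.
\item\label{B3} $A(\Gamma)$ contains no copy of $A(C_n)$ with $n\geq 4$.
\item\label{B4} $\Gamma$ is chordal, no triangle has two heavy edges, and the common neighbours of the two ends of any heavy edge span a complete graph without heavy edges.
\end{enumerate}
\end{thm}

\noindent By work of Gordon \cite{Gordon} and Wise \cite{WiseLast}, condition (\ref{B4}) holds exactly when $A(\Gamma)$ is coherent.
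For right-angled Artin groups it says that $\Gamma$ is chordal.

Rips constructed finitely generated subgroups of hyperbolic groups with unsolvable membership problem \cite{Rips}.
His subgroups are not finitely presented, and as far as we know it has remained open whether finitely presented examples exist.
The closest result we know is due to Brady, Dison and Riley, who found free subgroups of hyperbolic groups with Ackermannian distortion \cite{BDR}.
The method behind Theorem \ref{mainA} answers this question as well.

\begin{thm}\label{mainC}
There is a hyperbolic group $G$ with a free subgroup of rank two whose membership problem is unsolvable.
Moreover $G$ is virtually compact special, and is the fundamental group of a finite aspherical $2$-complex.
\end{thm}

\noindent The rank cannot be lowered, since cyclic subgroups of hyperbolic groups are quasiconvex.
The ambient groups in Theorems \ref{mainA} and \ref{mainC} have solvable word problem, so no computable function bounds the distortion of these free subgroups.

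\subsection{Walls and their D\textnormal{ilation}}

Wise cubulated tubular groups using \emph{immersed walls}, which are graphs assembled from circles in tori and arcs in cylinders \cite{WiseTubular}.
Woodhouse indexed the parallel lifts of each circle by the integers, and observed that crossing a cylinder reindexes an arithmetic progression of them affinely \cite[Example 2.1]{Woodhouse}.
The product of the slopes around a loop in the wall defines his \emph{dilation function}.
He proved that the cubulation is infinite dimensional exactly when this function has infinite image for some wall.
Rubinstein and Wang had introduced the analogous invariant for surfaces in graph manifolds \cite{RW}, and Sun used a related construction in amalgams of hyperbolic $3$-manifold groups \cite{Sun}.

We take from \cite{Woodhouse} the idea that a wall can multiply and divide integers even when the ambient group has no distorted cyclic subgroup.
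We keep track of the whole affine map, and not only its slope.
Such maps simulate register machines, as Minsky \cite{Minsky} and Conway \cite{Conway} showed, and Aanderaa and Cohen used similar maps to build groups with unsolvable word problem \cite{AC}.
In our setting the computation is recorded by a double coset $HF$, where $H$ is the group of the wall and $F$ is generated by stable letters.
The passage from a double coset to a subgroup, by centralizing $F$ or doubling along it, is a known device; see \cite{Niblo}.
The resulting subgroup is free because the computations ending at a fixed configuration form a tree.

\section{A Motivating Example}

The following example contains the mechanism of the paper. The general statements that justify it are Proposition \ref{prop:wall} and Lemma \ref{lem:centralize}.

\begin{exmp}\label{exmp:collatz}
Let $P=\la a,b,c,d \mid [a,b],[b,c],[c,d]\ra$.
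This is a tubular group with vertex group $\la b,c\ra\cong\Z^2$ and stable letters $a,d$.
Put $F=\la a,d\ra$.
Take three circles $bc^{-2}$, $bc^{-1}$, $bc^{-3}$ in the torus and join them by four arcs, two in each cylinder, to obtain the subgroup
\[
H=\la\, bc^{-2},\;\; d^{-1}bc^{-1}d,\;\; d^{-2}bc^{-3}d^{2},\;\; ad,\;\; cac^{-2}d^{2}\,\ra .
\]
The cosets $Hc^n$ correspond to the parallel lifts of the first circle. For every $k\in\Z$,
\begin{align*}
Hc^{2k}\cdot ad &= Hb^kad = Had^{\,0}b^kd = Hd^{-1}b^kd = Hc^{k},\\
Hc^{2k+1}\cdot ad^2 &= Hcb^kad^2 = Hcab^kd^2 = Hd^{-2}c^2b^kd^2 = Hc^{3k+2}.
\end{align*}
Thus the two loops of arcs dilate by $1/2$ and $3/2$, and together they apply the Collatz map $2k\mapsto k$, $2k+1\mapsto 3k+2$.
Proposition \ref{prop:wall} shows that these moves generate all coincidences among the double cosets $Hc^nF$.
Hence $c^n\in HcF$ if and only if the Collatz trajectory of $n$ reaches $1$.

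Adding a generator $t$ that commutes with $a$ and $d$ turns $P$ into $A(C_5)$.
By Lemma \ref{lem:centralize}, applied to $c^{-1}Hc$, the element $c^ntc^{-n}$ lies in $\la H,ctc^{-1}\ra$ if and only if $c^n\in HcF$.
So the $3n+1$ conjecture asserts that this six generator subgroup contains $c^ntc^{-n}$ for all $n\geq1$.
\end{exmp}

\section{Double Cosets of Walls are Components of Graphs}\label{sec:walls}

Let $K$ be a group. For $e$ in a finite set, let $x_e,y_e\in K$ have infinite order. Define
\[
P=\la K,\ s_e \mid s_e^{-1}x_es_e=y_e\ra, \qquad F=\la s_e\ra\leqslant P .
\]
Killing $K$ retracts $P$ onto $F$, and $F$ is free on the $s_e$.

\begin{defn}\label{defn:pattern}
A \emph{wall pattern} for $P$ consists of the following data.
\begin{enumerate}
\item A finite family $(\phi_j)_{j\in J}$ of epimorphisms $K\to\Z$. Each has finitely generated free kernel and is nonzero on every $x_e$ and $y_e$. The group $K$ acts on the right on $\Omega=J\times\Z$ by $(j,k)\cdot g=(j,k+\phi_j(g))$.
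\item For each $e$, an $\la x_e\ra$-invariant set $\Omega_e\subseteq\Omega$ and an injection $\sigma_e:\Omega_e\to\Omega$ satisfying $\sigma_e(\omega\cdot x_e)=\sigma_e(\omega)\cdot y_e$.
\end{enumerate}
An \emph{arc} of type $e$ is an $\la x_e\ra$-orbit in $\Omega_e$. There are finitely many arcs.
The \emph{index graph} $\Delta$ has vertex set $\Omega$, and an edge labelled $s_e$ from $\omega$ to $\sigma_e(\omega)$ for each $e$ and each $\omega\in\Omega_e$.
\end{defn}

\begin{rem}
On each arc, $\sigma_e$ has the form
\[
\big(j,\ r+k\phi_j(x_e)\big)\longmapsto\big(j',\ r'+k\phi_{j'}(y_e)\big).
\]
When $K=\Z^2$, the kernel of $\phi_j$ is a circle in the torus, and $|\phi_j(x_e)|$ is its intersection number with $x_e$.
Up to sign and inversion, the slope $\phi_{j'}(y_e)/\phi_j(x_e)$ is then the weight from which the dilation function is computed in \cite[\S5]{Woodhouse}.
Unlike the walls considered there, ours may leave intersection points unmatched. This freedom will be used to make $H\cap F$ trivial.
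\end{rem}

\begin{prop}\label{prop:wall}
Fix a wall pattern and a vertex $\omega\in\Omega$, and let $\Delta_\omega$ be the component of $\omega$ in $\Delta$.
There is a finitely generated free subgroup $H\leqslant P$ such that:
\begin{enumerate}
\item\label{W1} for $g\in K$, we have $g\in HF$ if and only if $\omega\cdot g\in\Delta_\omega$;
\item\label{W2} if $\Delta_\omega$ is a tree, then $H\cap F=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X_K$ be a complex with one vertex and fundamental group $K$, and represent $x_e,y_e$ by based loops.
For each $e$ attach a cylinder $S^1\times[0,1]$, with its initial end along $x_e$ and its terminal end along $y_e$.
The resulting graph of spaces $X$ has fundamental group $P$, and $s_e$ is represented by the segment $\{*\}\times[0,1]$.

Let $X_j\to X_K$ be the cover corresponding to $\ker\phi_j$.
Identify the vertices of $\bigsqcup_jX_j$ with $\Omega$, so that path lifting gives the action in Definition \ref{defn:pattern}.
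The elevations of the initial end of the $e$-th cylinder correspond to the $\la x_e\ra$-orbits in $\Omega$, and those of its terminal end to the $\la y_e\ra$-orbits.
These orbits are infinite, so every elevation is a line.

For each arc of type $e$, attach a strip $\mathbb{R}\times[0,1]$ covering the $e$-th cylinder, so that the segments $\{k\}\times[0,1]$ are the edges of $\Delta$ that start in this arc.
The equivariance of $\sigma_e$ makes this possible. Its injectivity ensures that no elevation receives two strips.
Call the resulting space $Y$.

At each elevation that received no strip, attach a new strip, and attach a new copy of the universal cover of $X_K$ to the far side of that strip.
Repeat this indefinitely at the vacant elevations in the new copies.
The result is a covering space $\widehat Y\to X$.
Its underlying graph consists of the finite underlying graph of $Y$ with trees attached.
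Let $H=\pi_1(\widehat Y,\omega)\leqslant P$.
All the strips and all the new vertex spaces are simply connected.
Therefore $H$ is a free product of finitely many of the groups $\ker\phi_j$ and a free group of finite rank.
In particular $H$ is finitely generated and free.

The group $P$ acts on the right on the vertices of $\widehat Y$, and $H$ is the stabilizer of $\omega$.
So $g\in HF$ if and only if $\omega\cdot g=\omega\cdot f$ for some $f\in F$.
Write $f\in F$ as a reduced word in the $s_e$ and lift it to a path starting at $\omega$.
The lift crosses one strip for each letter.
It does not backtrack in the underlying graph of $\widehat Y$, because consecutive letters crossing one strip in opposite directions would be mutually inverse.
If the lift ends in $\Omega$, it therefore never enters one of the attached trees, and it is an edge path without backtracking in $\Delta$.
Conversely, every edge path in $\Delta$ is the lift of a word in the $s_e$.
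Thus $(\omega\cdot F)\cap\Omega$ is the vertex set of $\Delta_\omega$, which proves (\ref{W1}).
A nontrivial element of $H\cap F$ gives a nontrivial closed path without backtracking in $\Delta_\omega$, which proves (\ref{W2}).
\end{proof}

\noindent We now specify the graph that the walls will be made to realize.

\begin{defn}
An \emph{affine system} is a list of maps $\lambda_1,\ldots,\lambda_{2h}:\Z\to\Z$ of the form $\lambda_j(k)=p_jk+r_j$, with integers $p_j\geq1$ and $r_j$.
Its \emph{graph} $\Theta$ has vertex set $\Z$, and an edge from $\lambda_{2i-1}(k)$ to $\lambda_{2i}(k)$ for each $1\leq i\leq h$ and $k\in\Z$.
The component of $0$ is denoted $\Theta_0$.
\end{defn}

\noindent The encoding in the next lemma is that of Minsky and Conway.

\begin{lem}\label{lem:machine}
There is an affine system for which $\Theta_0$ is a tree whose vertex set is not recursive.
\end{lem}

\begin{proof}
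A register machine has finitely many registers holding nonnegative integers, and states $0,\ldots,Q-1$. The state $0$ halts.
Each state $q\neq0$ carries an instruction of one of two kinds:
\begin{itemize}
\item[(a)] add $1$ to register $i$ and go to state $q'$;
\item[(b)] if register $i$ is positive, subtract $1$ from it and go to state $q'$; otherwise go to state $q''$.
\end{itemize}
Let $E\subseteq\N$ be recursively enumerable but not recursive.
There is a machine which, started in state $1$ with registers $(m,0,\ldots,0)$, halts if and only if $m\in E$ \cite{Minsky}.
We may assume that it empties every register before it halts.

Every integer is uniquely of the form $[y,q]=Q(y-1)+q$ with $y\in\Z$ and $0\leq q<Q$.
Let $\pi_i$ be the $i$-th prime. Encode the configuration with state $q$ and registers $(m_1,m_2,\ldots)$ by $[\prod_i\pi_i^{m_i},q]$.
For each state $q\neq0$ take the following edges, for all $k\in\Z$, according to the kind of its instruction:
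\begin{itemize}
\item[(a)] $[k,q]\to[\pi_ik,q']$;
\item[(b)] $[\pi_ik,q]\to[k,q']$, and $[\pi_ik+r,q]\to[\pi_ik+r,q'']$ for $0<r<\pi_i$.
\end{itemize}
All these expressions are affine in $k$ with positive slope, so they define an affine system.
Exactly one edge leaves $[y,q]$ if $q\neq0$, and no edge leaves $[y,0]$.
The edge leaving the code of a configuration ends at the code of the next configuration.

Let $B$ be the set of vertices from which a directed path leads to $0=[1,0]$.
If an edge ends in $B$, then it starts in $B$.
If an edge starts at $u\in B$, then $u\neq0$, and this edge is the first edge of the path from $u$ to $0$, so it ends in $B$.
Hence $B$ is the vertex set of $\Theta_0$.

Define the height of $u\in B$ to be the length of its unique directed path to $0$.
Every edge of $\Theta_0$ lowers the height by one.
Two edges would leave the highest vertex of an embedded cycle, so $\Theta_0$ is a tree.
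Finally, $[2^m,1]\in B$ if and only if $m\in E$, so $B$ is not recursive.
\end{proof}

\noindent This affine system is fixed for the rest of the paper.

\section{Long Cycles Give Unsolvable Membership Problems}\label{sec:cycles}

\begin{lem}\label{lem:centralize}
Let $F$ and $H$ be subgroups of a group $P$. Let $G=\la P,t\mid [t,f]=1 \text{ for } f\in F\ra$ and $L=\la H,t\ra$.
For $g\in P$, we have $gtg^{-1}\in L$ if and only if $g\in HF$.
If $H\cap F=1$, then $L=H*\la t\ra$.
\end{lem}

\begin{proof}
If $g=hf$ with $h\in H$ and $f\in F$, then $gtg^{-1}=hth^{-1}\in L$.
For the converse, map $G$ to $\Z[P/F]\rtimes P$ by the identity on $P$, sending $t$ to the basis element $F$.
The image of $L$ lies in $\Z[HF/F]\rtimes H$, and the image of $gtg^{-1}$ is the basis element $gF$.
So $gtg^{-1}\in L$ implies $g\in HF$.
The last statement is Britton's Lemma, since no nontrivial element of $H$ lies in $F$.
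\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
List the vertices of $C_n$ in cyclic order as $t,a,b_1,\ldots,b_\ell,d$, where $\ell=n-3\geq2$.
Put $b=b_1$ and $c=b_\ell$.
Let $K$ be the right-angled Artin group on the path $b_1,\ldots,b_\ell$, and let
\[
P=\la K,a,d\mid a^{-1}ba=b,\ d^{-1}cd=c\ra,\qquad F=\la a,d\ra .
\]
Then $A(C_n)$ is obtained from $P$ by adding the stable letter $t$ centralizing $F$.
We construct a wall pattern for $P$ whose index graph collapses onto $\Theta$.

Add to the affine system the map $\lambda_0(k)=k$, with $p_0=1$.
Let $J=\{0,\ldots,2h\}$, and let $M$ be a positive common multiple of the $p_j$.
Define epimorphisms $\phi_j:K\to\Z$ by
\[
\phi_j(b_1)=M/p_j,\qquad \phi_j(b_2)=\cdots=\phi_j(b_\ell)=1 .
\]
The group $K$ is the amalgam of the groups $\la b_i,b_{i+1}\ra\cong\Z^2$ along the cyclic groups $\la b_i\ra$, $1<i<\ell$.
Since $\phi_j$ is nonzero on every $b_i$, its kernel acts on the Bass--Serre tree with finite quotient, trivial edge stabilizers and infinite cyclic vertex stabilizers.
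So the kernel is finitely generated and free.

Define $\lambda:\Omega\to\Z$ by $\lambda(j,k)=\lambda_j(k)$.
The fibre $\lambda^{-1}(m)$ contains $(0,m)$, and contains at most one point of each line $\{j\}\times\Z$.
Order each fibre by the first coordinate.
Let $\sigma_a$ send each point to the next point of its fibre, and leave $\sigma_a$ undefined at the last point. This map is injective.
The element $b$ preserves each line, and
\[
\lambda\big((j,k)\cdot b\big)=p_j(k+M/p_j)+r_j=\lambda(j,k)+M .
\]
Hence $b$ induces an order preserving bijection $\lambda^{-1}(m)\to\lambda^{-1}(m+M)$.
It follows that the domain of $\sigma_a$ is $\la b\ra$-invariant, and that $\sigma_a$ commutes with $b$.
Next define $\sigma_d(2i-1,k)=(2i,k)$ for $1\leq i\leq h$ and $k\in\Z$.
This map is injective, and it commutes with $c$ because $\phi_j(c)=1$ for all $j$.
We have defined a wall pattern.

The edges of $\Delta$ labelled $a$ join the points of each fibre of $\lambda$ into a finite path.
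Collapse each of these paths to a point.
The remaining edges join $\lambda_{2i-1}(k)$ to $\lambda_{2i}(k)$, so the quotient is $\Theta$.
Let $\omega=(0,0)$.
Then $\Delta_\omega$ is a tree, and $\omega\cdot c^m=(0,m)$ lies in $\Delta_\omega$ if and only if $m\in\Theta_0$.
Proposition \ref{prop:wall} gives a finitely generated free subgroup $H\leqslant P$ with
\begin{equation}\label{eq:coset}
H\cap F=1\qquad\text{and}\qquad c^m\in HF\iff m\in\Theta_0 .
\end{equation}
By Lemma \ref{lem:centralize}, the subgroup $L=\la H,t\ra$ of $A(C_n)$ is finitely generated and free, and $c^mtc^{-m}\in L$ if and only if $m\in\Theta_0$.
Lemma \ref{lem:machine} now shows that membership in $L$ is unsolvable.
\end{proof}

\begin{rem}
For $n=5$ the group $P$ is the one in Example \ref{exmp:collatz}. It is the fundamental group of the complement of a chain of four circles in $S^3$.
So \eqref{eq:coset} exhibits a double coset of finitely generated free subgroups with unsolvable membership problem in a $3$-manifold group.
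By contrast, Friedl and Wilton proved that membership in subgroups of $3$-manifold groups is solvable \cite{FW}.
\end{rem}

\section{Classifying Artin Groups with Solvable Membership Problem}

An embedding of finitely generated groups is computable on words. So a subgroup with unsolvable membership problem in one group has unsolvable membership problem in every finitely generated overgroup.
We use without further comment van der Lek's theorem that $A(\Gamma')$ embeds naturally in $A(\Gamma)$ whenever $\Gamma'$ is an induced subgraph of $\Gamma$ \cite{vdL}.

A nonempty set of vertices of $\Gamma$ is \emph{irreducible spherical} if it generates a finite irreducible Coxeter group.
Let $\Gamma^\dagger$ be the graph whose vertices are these sets.
Two of them are joined by an edge labelled $2$ if one contains the other, or if every vertex of one is joined to every vertex of the other by an edge labelled $2$.
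We need the following cases of a theorem from \cite{JS}.

\begin{thm}[Jankiewicz--Schreve]\label{thm:JS}
Suppose that no three vertices of $\Gamma$ generate a finite Coxeter group, or that $\Gamma$ is a triangle with labels $2,3,m$ where $m\in\{3,4,5\}$.
Then $A(\Gamma^\dagger)$ embeds in $A(\Gamma)$.
\end{thm}

\begin{lem}\label{lem:subdivide}
Let $\Gamma$ be a labelled cycle of length $k$ with $r$ heavy edges.
If $k\geq4$, or if $k=3$ and $r\geq2$, then $A(\Gamma)$ contains $A(C_{k+r})$.
\end{lem}

\begin{proof}
Theorem \ref{thm:JS} applies to $\Gamma$.
Consider the subgraph of $\Gamma^\dagger$ induced on the vertices and the heavy edges of $\Gamma$.
Two vertices of $\Gamma$ are adjacent in it exactly when they span an edge labelled $2$.
No triangle of $\Gamma$ has two edges labelled $2$, so a heavy edge is adjacent only to its two ends.
The subgraph is therefore $\Gamma$ with each heavy edge subdivided, which is $C_{k+r}$.
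\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:braids}]
The group $B_4$ is the Artin group of the triangle with labels $2,3,3$, so it contains $A(C_5)$ by Lemma \ref{lem:subdivide}. It embeds in $B_n$ for $n\geq4$.
Since $A(C_5)$ has trivial centre, it also embeds in $B_4/Z(B_4)$. This quotient is a subgroup of $\Aut(F_2)$ \cite{DFG}, and hence of $\Aut(F_n)$.

A surface with $3g-3+p\geq2$ contains an essential five-holed sphere or two-holed torus, and these two surfaces have isomorphic curve graphs \cite{Luo}.
In a five-holed sphere, the curves surrounding cyclically consecutive pairs of holes span an induced $5$-cycle.
Sufficiently high powers of the Dehn twists about the curves of such a cycle generate $A(C_5)$ \cite{Koberda}.
In each case Theorem \ref{mainA} applies.
\end{proof}

\noindent For the positive direction of Theorem \ref{mainB} we use the folding theorem of \cite{KWM}, in the following form.

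\begin{thm}[Kapovich--Weidmann--Myasnikov]\label{thm:KWM}
Consider a finite graph of groups with finitely generated abelian edge groups, and finitely presented vertex groups that have solvable uniform membership problem.
Suppose that for each vertex group $V$ and incident edge group $C$ there is an algorithm which, given $g\in V$ and finitely many generators of a subgroup $H\leqslant V$,
\begin{enumerate}
\item decides whether $H\cap gC$ is empty, and produces an element if it is not;
\item computes generators of $H\cap C$.
\end{enumerate}
Then the fundamental group has solvable uniform membership problem.
\end{thm}

\begin{lem}\label{lem:benign}
If $V$ is virtually $F_r\times\Z^k$ and $C\leqslant V$ is abelian, then the algorithms in Theorem \ref{thm:KWM} exist, and $V$ has solvable uniform membership problem.
\end{lem}

\begin{proof}
For the finite index subgroup $V_0=F_r\times\Z^k$ these algorithms are given by Delgado and Ventura \cite{DV}.
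Schreier's method computes generators of $H_0=H\cap V_0$ and $C_0=C\cap V_0$, and finite decompositions $H=\bigcup h_iH_0$ and $C=\bigcup c_jC_0$.
The set $H\cap gC$ is the union of the sets $h_i(H_0\cap h_i^{-1}gc_jC_0)$.
Such a set is empty unless $h_i^{-1}gc_j\in V_0$, and in that case the algorithm for $V_0$ applies to it.
Taking $g=1$, the group $H\cap C$ is generated by $H_0\cap C_0$ together with one element from each of these sets that is nonempty.
Taking $C=1$ solves the membership problem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
(\ref{B1}) $\Rightarrow$ (\ref{B2}) is clear.

(\ref{B2}) $\Rightarrow$ (\ref{B3}) is Mihailova's theorem for $n=4$, and Theorem \ref{mainA} for $n\geq5$.

(\ref{B3}) $\Rightarrow$ (\ref{B4}).
By Lemma \ref{lem:subdivide}, the graph $\Gamma$ is chordal and no triangle has two heavy edges.
Let $uv$ be a heavy edge, and let $x,y$ be distinct common neighbours of $u$ and $v$.
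The four edges from $\{x,y\}$ to $\{u,v\}$ are labelled $2$, so $A(\Gamma)$ contains $\la u,v\ra\times\la x,y\ra$.
The first factor contains $F_2$ by Theorem \ref{thm:JS}.
So does the second, unless $xy$ is an edge labelled $2$.
As $F_2\times F_2=A(C_4)$ is excluded, $xy$ is such an edge.

(\ref{B4}) $\Rightarrow$ (\ref{B1}).
Since $\Gamma$ is chordal, its maximal cliques are the vertices of a tree in which the cliques containing any given vertex of $\Gamma$ span a subtree \cite{Gavril}.
Comparing presentations shows that $A(\Gamma)$ is the corresponding tree of groups.
Its vertex groups are the Artin groups of the maximal cliques, and its edge groups are the Artin groups of intersections of two distinct maximal cliques.

By (\ref{B4}), a clique contains at most one heavy edge, and a heavy edge lies in exactly one maximal clique.
So the edge groups are free abelian.
Each vertex group is free abelian, or is the product of a free abelian group with the Artin group of a single heavy edge.
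The Artin group of a heavy edge is a central extension of a virtually free group by $\Z$, so it is virtually $F_r\times\Z$.
Now apply Lemma \ref{lem:benign} and Theorem \ref{thm:KWM}.
\end{proof}

\section{Free Subgroups of Hyperbolic Groups Need Not be Recursive}

Definition \ref{defn:pattern} does not require the vertex group to be abelian, and we now take it to be hyperbolic.
A family of subgroups $\{C_j\}$ of a group is \emph{malnormal} if $C_i\cap gC_jg^{-1}\neq1$ implies that $i=j$ and $g\in C_i$.
We use the following combination of published results.

\begin{thm}\label{thm:combination}
Consider a finite graph of hyperbolic groups in which the edge groups at each vertex form a malnormal family of quasiconvex subgroups.
Its fundamental group is hyperbolic, and it is virtually compact special if the vertex groups are.
\end{thm}

\noindent Indeed, the action on the Bass--Serre tree is acylindrical.
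So the group is hyperbolic by the theorem of Bestvina and Feighn \cite{BF}, and the edge groups are quasiconvex in it \cite{Kapovich}.
The last statement is then Wise's quasiconvex hierarchy theorem \cite{WiseBook}.

The proof of Theorem \ref{mainC} has four stages.
\begin{enumerate}
\item Realize $\Theta$ as the index graph of a wall pattern in a hyperbolic group $P$.
\item Check that $F$ is malnormal and quasiconvex in $P$.
\item Double $P$ along $F$, which turns the double coset into a free subgroup.
\item Reduce the rank of this subgroup to two.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{mainC}]
\underline{\textbf{Stage 1:}}
The mapping torus of an atoroidal automorphism of $F_3$ is hyperbolic \cite{Brinkmann}.
It is virtually compact special and virtually surjects onto $F_2$ \cite{HW,Agol}.
Passing to a finite index subgroup gives a torsion-free, hyperbolic, virtually compact special group $K$ with first Betti number at least two, and an epimorphism $\phi:K\to\Z$ with finitely generated free kernel.
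Choose $\psi$ so that $(\phi,\psi):K\to\Z^2$ is surjective, and choose $z\in K$ with $\phi(z)=1$.

For $1\leq j\leq2h$ choose $w_j\in K$ with image $(p_j,1+jp_j)$ in $\Z^2$.
These vectors are primitive and distinct, and their first coordinates are positive, so no two are proportional.
Hence no $w_j$ is a proper power, and nontrivial powers of $w_i$ and $w_j$ are not conjugate when $i\neq j$.
Maximal cyclic subgroups of a torsion-free hyperbolic group are malnormal and quasiconvex.
So the $\la w_j\ra$ form a malnormal family of quasiconvex subgroups.
By Theorem \ref{thm:combination}, the group
\[
P=\la K,s_1,\ldots,s_h\mid s_i^{-1}w_{2i-1}s_i=w_{2i}\ra
\]
is hyperbolic and virtually compact special. Let $F=\la s_1,\ldots,s_h\ra$.

Take the single epimorphism $\phi$, so that $\Omega=\Z$, and put $\sigma_i(\lambda_{2i-1}(k))=\lambda_{2i}(k)$.
Since $\phi(w_j)=p_j$, this is a wall pattern, and its index graph is $\Theta$.
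Proposition \ref{prop:wall}, applied with $\omega=0$, gives a finitely generated free subgroup $H\leqslant P$ with
\[
H\cap F=1\qquad\text{and}\qquad z^m\in HF\iff m\in\Theta_0 .
\]

\underline{\textbf{Stage 2:}}
The subgroup $F$ is a retract of $P$, so it is quasiconvex.

\begin{claim}
$F$ is malnormal in $P$.
\end{claim}

\begin{proof}
Let $T$ be the Bass--Serre tree of $P$, and let $v$ be the vertex with stabilizer $K$.
The orbit $Fv$ is the vertex set of a subtree $T_F$ isomorphic to the Cayley tree of $F$.
The $2h$ edges of $T_F$ at $v$ lie in distinct $K$-orbits, and their stabilizers are the groups $\la w_j\ra$.

Suppose that $F\cap gFg^{-1}$ contains a nontrivial element.
Its axis lies in $T_F\cap gT_F$.
Choose a vertex $f_1v=gf_2v$ on this axis, with $f_1,f_2\in F$, and put $k=f_1^{-1}gf_2\in K$.
Then $T_F$ and $kT_F$ share two edges at $v$.
If $\epsilon$ is one of them, then $k^{-1}\epsilon$ is an edge of $T_F$ at $v$ in the same $K$-orbit as $\epsilon$, so it equals $\epsilon$.
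Thus $k\in\la w_i\ra\cap\la w_j\ra$ for some $i\neq j$.
Hence $k=1$ and $g\in F$.
\end{proof}

\underline{\textbf{Stage 3:}}
Let $g\mapsto\bar g$ be an isomorphism from $P$ to a second copy $\bar P$, and let $D=P*_{F=\bar F}\bar P$.
By Stage 2 and Theorem \ref{thm:combination}, the group $D$ is hyperbolic and virtually compact special.
Let $L=\la H,\bar H\ra$.
Since $H\cap F=1$, every alternating product of nontrivial elements of $H$ and $\bar H$ is reduced in $D$.
So $L=H*\bar H$ is finitely generated and free.

For $g\in P$ we check that $g\bar g^{-1}\in L$ if and only if $g\in HF$.
If $g=xf$ with $x\in H$ and $f\in F$, then $g\bar g^{-1}=x\bar x^{-1}\in L$.
Conversely, suppose that $g\bar g^{-1}\in L$. We may assume that $g\notin F$, so that $g\bar g^{-1}$ is reduced of length two.
Reduced expressions for one element have the same length and the same sequence of factors.
Hence $g\bar g^{-1}=x\bar y$ with $x,y\in H$, and $x^{-1}g=\bar y\bar g$ lies in $P\cap\bar P=F$.
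Therefore $z^m\bar z^{-m}\in L$ if and only if $m\in\Theta_0$, and $L$ has unsolvable membership problem in $D$.

\underline{\textbf{Stage 4:}}
Let $l_1,\ldots,l_N$ be a basis of $L$. In the free group $U=\la\alpha,\beta\ra$ put
\[
W_j=\alpha\beta^{100j+1}\,\alpha\beta^{100j+2}\cdots\alpha\beta^{100j+100},\qquad 1\leq j\leq N .
\]
In a reduced product of the $W_j^{\pm1}$, cancellation affects at most two syllables at each end of each factor. So the $W_j$ freely generate a subgroup of $U$.
Hence
\[
G=\la D,\alpha,\beta\mid l_j=W_j \text{ for } 1\leq j\leq N\ra
\]
is an amalgam $D*_LU$.
In particular $U$ embeds in $G$, and $U\cap D=L$.
So $z^m\bar z^{-m}\in U$ if and only if $m\in\Theta_0$, and $U$ has unsolvable membership problem in $G$.

To see that $G$ is hyperbolic, regard it as the quotient of $D*\la\alpha\ra*\la\beta\ra$ by the relators $l_j^{-1}W_j$.
Each relator has $201$ syllables.
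No power of $\beta$ occurs twice as a syllable of the cyclic relators and their inverses, so a piece has no $\beta$-syllable in its interior.
At most two syllables lie between consecutive $\beta$-syllables, so a piece has at most four syllables.
The presentation therefore satisfies the $C'(1/6)$ condition over the free product.
A finite $C'(1/6)$ presentation over a free product of hyperbolic groups defines a hyperbolic group \cite{Pankratev}.
This group acts geometrically on a CAT(0) cube complex if the factors do \cite{MS}, and $D$ does so because it is hyperbolic and virtually compact special \cite{WiseBook}.
Agol's theorem \cite{Agol} then shows that $G$ is virtually compact special.

Finally, each of $K$, $P$, $D$, $G$ is a finite graph of groups whose edge groups are finitely generated and free, and whose vertex groups are finitely generated free groups or occur earlier in this list.
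By induction each is the fundamental group of a finite aspherical $2$-complex.
\end{proof}

\end{document}
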